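\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Bounded cohomology for spheres and $3$-manifolds]{Bounded cohomology of homeomorphism and diffeomorphism groups of spheres and $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\Diff^r_+(S^n)$ has no real bounded cohomology in positive degrees for all $n\geq 3$ and $0\leq r\leq\infty$. The case $n=3$ and the case $r=0$ of homeomorphisms are new. We prove the same for the identity component of the homeomorphism or diffeomorphism group of any compact $3$-manifold. For $S^2$ we prove vanishing up to degree four.
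\end{abstract}

\maketitle

\section*{Introduction}

The bounded cohomology of a transformation group, viewed as a discrete group, depends strongly on the dimension of the manifold. For the circle it is a polynomial ring on the Euler class \cite{MN23}, and for closed orientable surfaces of positive genus it is infinite dimensional in degree two \cite{BHW22}. For $\R^n$ it vanishes in all positive degrees \cite{FMN24}. For spheres of dimension $n\geq2$, Monod and Nariman proved vanishing in degrees two and three, and also in degree four when $n=3$ and $r\neq4$ \cite[Theorems 1.8 and 1.10]{MN23}. Zhou \cite{Zho24} then proved that $\Diff^r_+(S^n)$ is boundedly acyclic for $n\geq4$ and $1\leq r\leq\infty$, leaving open the dimensions two and three and the homeomorphism groups.

Our main result settles every case with $n\geq 3$. We write $\Diff^0=\Homeo$.

\begin{thm}\label{main}
$\Diff^r_+(S^n)$ is boundedly acyclic for $n\geq3$ and $0\leq r\leq\infty$.
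\end{thm}

The restriction $\Homeo_+(D^{n+1})\to\Homeo_+(S^n)$ induces an isomorphism in bounded cohomology \cite[Corollary G]{FMN24}. So we obtain the following, which answers \cite[Question 7.4]{MN23} for $n\geq 3$.

\begin{corollary}
For $n\geq3$, every nonzero real cohomology class of positive degree of the discrete group $\Homeo_+(S^n)$ is unbounded, and $\Homeo_+(D^{n+1})$ is boundedly acyclic.
\end{corollary}

In dimension three the proof applies to every manifold. Burago, Ivanov and Polterovich \cite{BIP08} showed that the identity component of the diffeomorphism group of a closed $3$-manifold has no unbounded quasimorphism. We obtain vanishing in all degrees.

\begin{thm}\label{three}
Let $M$ be a compact connected $3$-manifold and $0\leq r\leq\infty$. Then $\Diff^r_0(M)$ is boundedly acyclic. Hence $\Diff^r_c(M)$ has the same bounded cohomology as the mapping class group $\Diff^r_c(M)/\Diff^r_0(M)$.
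\end{thm}

For the $2$-sphere we settle the first open degree, which was asked about in \cite[Question 7.3]{MN23}.

\begin{thm}\label{two}
$H^d_b(\Diff^r_+(S^2))=0$ for $1\leq d\leq4$ and $0\leq r\leq\infty$.
\end{thm}

The outline of the proof of Theorem \ref{main} is that of \cite{MN23,Zho24}: an action on fat points reduces the problem to a punctured sphere, which is then cut along arcs. Zhou uses the complex of all disjoint systems of arcs. In dimension three these arcs knot and link, and control of the stabilizers and of the quotient is lost. We keep only the \emph{parallel} systems. The stabilizers and the quotient are then simple, but the complex is no longer defined by a generic relation. We show instead that its collapsible subcomplexes can be coned off, after a small push. This produces a Kan complex with abelian fundamental group, to which Gromov's vanishing theorem applies. The cone vertex is built by untying Brunnian tangles with moves that are invisible to all proper subtangles. That Brunnian tangles can be untied in this way is an idea of Habiro \cite{Hab07} and of Miyazawa and Yasuhara \cite{MY06}. We prove the version that we need using insertions of pure braids, in the spirit of Stanford \cite{Sta96}.

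One would like to have Theorem \ref{main} for all $n\geq2$. We do not achieve this: for $S^2$ the degrees $d\geq5$ remain open. Arcs in a surface cannot be made disjoint by general position, and Theorem \ref{two} rests on a separate argument with quasimorphisms.

\begin{notation}
The following conventions hold throughout.
\begin{itemize}
\item Groups are discrete, coefficients are real, $I=[0,1]$, and $0\leq r\leq\infty$. A group or a (semi-)simplicial set is \emph{boundedly acyclic} if $H^d_b$ vanishes for all $d>0$.
\item Manifolds are smooth, and ``smooth'' means $C^\infty$.
\item $\Diff^r_c(W)$ is the group of $C^r$-diffeomorphisms with compact support in $\inte W$. Its normal subgroup $\Diff^r_0(W)$ consists of those joined to the identity by an isotopy supported in a compact subset of $\inte W$.
\end{itemize}
\end{notation}

\section{Tools in bounded cohomology and differential topology}

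\subsection{Tools in bounded cohomology: extensions, group actions and cones.}

Amenable groups are boundedly acyclic. We also use the following known results.

\begin{lemma}[{\cite[Proposition 2.4]{MN23}, \cite[Proposition 11]{Mon22}}]\label{ext}
Let $H$ be a normal subgroup of $G$. If $H$ is boundedly acyclic, then $H^\bullet_b(G)\cong H^\bullet_b(G/H)$. If $G/H$ is amenable, then the restriction $H^\bullet_b(G)\to H^\bullet_b(H)$ is injective.
\end{lemma}

\begin{lemma}[{\cite[Proposition 3.2, Theorem 3.3, Remark 3.4]{MN23}}]\label{action}
\leavevmode
\begin{enumerate}
\item Let $\perp$ be a relation on a set which is \emph{generic}: for every finite subset, some element is related to all its members. Then the semi-simplicial set of pairwise related tuples is connected and boundedly acyclic.
\item Let $G$ act on a connected boundedly acyclic semi-simplicial set $X_\bullet$. Suppose that for each $p$ the stabilizers of $p$-simplices are boundedly acyclic and have finitely many isomorphism types. Then $H_b^\bullet(G)\cong H_b^\bullet(X_\bullet/G)$.
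\end{enumerate}
\end{lemma}

The next lemma is a small variant of \cite[Theorem 1.6]{MN23} and of a lemma in \cite{Zho24}.

\begin{lemma}\label{displace}
Let $W\cong\Sigma\times\R$ for some manifold $\Sigma$. Every group $H$ with $\Diff^r_0(W)\leq H\leq\Diff^r_c(W)$ is boundedly acyclic, and $\Diff^r_c(W)/\Diff^r_0(W)$ is abelian.
\end{lemma}

\begin{proof}
Let $C\subset W$ be compact. Multiply the unit vector field along $\R$ by a suitable nonnegative cutoff function. Its flow contains an element $t\in\Diff^\infty_0(W)$ with $t^m(C)\cap C=\varnothing$ for all $m\geq1$. So every finitely generated subgroup of $H$ commutes with its conjugates by $t^m$, $m\geq1$, for some $t\in H$. This implies bounded acyclicity \cite[Theorem 1.3]{CFFLM23}. Also, any $f,f'\in\Diff^r_c(W)$ satisfy $[f,tf't^{-1}]=1$ for some $t\in\Diff^r_0(W)$, which gives the second claim.
\end{proof}

For a simplicial complex $X$, let $X_\bullet$ be the simplicial set of ordered tuples of vertices, with repetitions allowed, that span a simplex. Its realization is homotopy equivalent to $|X|$. A finite complex is \emph{collapsible} if it is built from a vertex by \emph{elementary expansions}. Such an expansion adds two new simplices $\tau\neq\varnothing$ and $\sigma=\tau\cup\{v\}$ to a complex that already contains $\sigma-\{u\}$ for every $u\in\tau$. Barycentric subdivision preserves collapsibility.

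The following criterion will take the place of genericity.

\begin{proposition}\label{cone}
Let $X$ be a connected simplicial complex with amenable fundamental group. Suppose that for every collapsible $L$ and every simplicial map $f\colon L\to X$ there are a simplicial map $f'\colon L\to X$ and a vertex $c$ such that
\[
f(\sigma)\cup f'(\sigma)\quad\text{and}\quad f'(\sigma)\cup\{c\}
\]
are simplices for all $\sigma\in L$. Then $X_\bullet$ is boundedly acyclic.
\end{proposition}

\begin{proof}
Let $E_p$ be the set of simplicial maps $\sd^2\Delta^p\to X$. Then $E_\bullet=\mathrm{Ex}^2X_\bullet$, and the map $\lambda\colon X_\bullet\to E_\bullet$ induced by the last vertex maps is a weak equivalence \cite{Kan57}.

We claim that $E_\bullet$ is a Kan complex. A horn in it is a simplicial map $f\colon\sd^2\Lambda\to X$, where $\Lambda\subset\Delta^p$ is a horn. Since $\Lambda$ is a cone, $\sd^2\Lambda$ is collapsible, so we have $f'$ and $c$. A vertex $a$ of $\sd^2\Delta^p$ is a nonempty chain of faces of $\Delta^p$. Let $a^\Lambda$ be the subchain of the faces lying in $\Lambda$, and put
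\[
F(a)=\begin{cases}
f(a)&\text{if }a^\Lambda=a,\\
f'(a^\Lambda)&\text{if }\varnothing\neq a^\Lambda\neq a,\\
c&\text{if }a^\Lambda=\varnothing.
\end{cases}
\]
Given a simplex $a_0\subset\dots\subset a_m$, let $\sigma$ be the simplex of $\sd^2\Lambda$ formed by the nonempty $a_i^\Lambda$. If $a_i^\Lambda=a_i$ for some $i$, then no $a_l^\Lambda$ is empty, and the values of $F$ lie in $f(\sigma)\cup f'(\sigma)$. Otherwise they lie in $f'(\sigma)\cup\{c\}$. So $F$ is simplicial and fills the horn.

A connected Kan complex has the bounded cohomology of its fundamental group \cite{Gro82,Iva20}. Hence $E_\bullet$ is boundedly acyclic. Double subdivision gives a chain map $S\colon C_\bullet(E_\bullet)\to C_\bullet(X_\bullet)$ of $\ell^1$-norm at most $((p+1)!)^2$ in degree $p$. Both $S\lambda$ and the identity are natural in $X$. By acyclic models they are homotopic through a natural, and therefore bounded, chain homotopy. Thus $H_b^\bullet(X_\bullet)$ is a retract of $H_b^\bullet(E_\bullet)$.
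\end{proof}

\subsection{Tools in differential topology: fragmentation, extension and smoothing.}

We use smooth general position, smooth isotopy extension and the uniqueness of tubular neighborhoods \cite{Hir76} freely. We also need four classical facts, valid for all $r$.

\begin{enumerate}
\item[(F1)] If $\mathcal U$ is an open cover of $\inte W$, then the groups $\Diff^r_0(U)$, $U\in\mathcal U$, generate $\Diff^r_0(W)$.
\item[(F2)] Let $h_t$ be a $C^r$ ambient isotopy of a manifold without boundary, starting at the identity, and let $C$ be compact. Then some compactly supported $C^r$ ambient isotopy agrees with $h_t$ near $C$.
\item[(F3)] Let $j\in\{0,1\}$. Let $e$ be a $C^r$-embedding of a neighborhood of the core $\{0\}\times I^j\subset\R^{n-j}\times I^j$ into an $n$-manifold $N$, with $e^{-1}(\partial N)$ the part lying in $\R^{n-j}\times\partial I^j$. Suppose that $e$ is a smooth embedding near $\{0\}\times\partial I^j$. Then for every open neighborhood $U$ of the image of the core there is $h\in\Diff^r_0(U)$ such that $he$ is a smooth embedding near the core.
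\item[(F4)] Let $N$ be a compact $3$-manifold. If $g\in\Diff^r_0(N)$ is a smooth embedding near a closed set $C$, then some element of $\Diff^\infty_0(N)$ agrees with $g$ near $C$.
\end{enumerate}

For $r\geq1$, see \cite{Ban97,Pal60} for (F1) and (F2), while (F3) and (F4) follow by smooth approximation. For $r=0$, (F1) and (F2) are in \cite[\S1]{EK71}. Fact (F3) is then the smoothing of $0$- and $1$-handles: see \cite{KS77} for $n\geq5$, \cite[\S2.2]{Qui82} for $n=4$, and \cite{Moi77,Ham76,Mun60} for $n\leq3$. Fact (F4) combines the relative smoothing of homeomorphisms of $3$-manifolds \cite{Moi77,Ham76,Mun60} with the theorem that topologically isotopic diffeomorphisms of a $3$-manifold are smoothly isotopic \cite{Cer68,Hat83}.

\subsection{Parallel arcs and Brunnian tangles.}\label{setting}

Let $N$ be one of the following $n$-manifolds:
\begin{itemize}
\item a compact connected $3$-manifold with nonempty boundary;
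\item $S^n$, $n\geq4$, minus the interiors of $k+1\geq1$ disjoint round balls.
\end{itemize}
Then $N$ is obtained by attaching $k$ handles of index $n-1$ to a manifold $N_0$, which is a (possibly nonorientable) handlebody in the first case and a ball in the second. We assume $k\geq1$. Parametrize these handles by a smooth embedding
\[
\kappa\colon\R^{n-1}\times I\times\{1,\dots,k\}\longrightarrow N,
\]
where $\R^{n-1}$ is the open core disc and the ends $\R^{n-1}\times\partial I$ go to $\partial N$.

For $y\in\R^{n-1}$, let $K_y$ be the germ of $\kappa$ along $\{y\}\times I\times\{1,\dots,k\}$. A \emph{system with label $y$} is the germ, along the same set, of a $C^r$-embedding into $N$ that agrees with $\kappa$ near the ends and maps the rest to $\inte N$. The \emph{core} $|K|$ of a system $K$ is the image of this set, a union of $k$ arcs. The core of a smooth system has a normal framing. Two families of disjoint smooth systems with the same labels differ by an element of $\Diff^\infty_0(N)$ exactly when their framed cores are isotopic relative to a neighborhood of $\partial N$.

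For a finite nonempty set $Y\subset\R^{n-1}$ put $W_Y=\inte N-\bigcup_{y\in Y}|K_y|$, and write $W_y$ for $W_{\{y\}}$.

\begin{lemma}\label{complement}
$W_Y$ is diffeomorphic to a product $\Sigma\times\R$. Moreover, $W_y$ contains a finite graph, its \emph{spine}, such that $\Diff^\infty_0(W_y)$ moves any compact set into any neighborhood of this graph.
\end{lemma}

\begin{proof}
Since $|K_y|$ consists of the cocores of the handles, $W_y\cong\inte N_0$. This gives the second claim. For $y\in Y$, the remaining arcs are simultaneously parallel into the boundary of $N_0$, along disjoint paths in $\R^{n-1}$ leading to $y$. If $n=3$, removing them adds $1$-handles, and the interior of a handlebody is the product of a surface with $\R$. If $n\geq4$, then $W_Y\cong(\R^{n-1}-P)\times\R$ with $P$ finite.
\end{proof}

For the rest of this section $n=3$ and everything is smooth. Fix a label $y_0$ and put $W=W_{y_0}$. Fix also a finite set $Y$ of other labels, called \emph{colors}. A \emph{tangle} is a family $T=(T_y)_{y\in Y}$ of framed cores of systems with these labels, disjoint from each other and from $|K_{y_0}|$. Isotopies of tangles have compact support in $W$, and framings are taken up to homotopy relative to a neighborhood of $\partial N$. Let $T^0=(|K_y|)_{y\in Y}$. A tangle is \emph{trivial} if it is isotopic to $T^0$. We write $T-j$ for $T$ with the color $j$ deleted, and call it trivial if it is isotopic to $T^0-j$.

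\begin{lemma}\label{invisible}
If $a\in\Diff^\infty_c(W)$, then $aT$ is isotopic to $T$.
\end{lemma}

\begin{proof}
By general position and Lemma \ref{complement}, there is $h\in\Diff^\infty_0(W)$ such that $hT$ misses the support of $a$. Then $aT$ is isotopic to $ahT=hT$, which is isotopic to $T$.
\end{proof}

Let $D\subset W$ be a cooriented closed disc, transverse to $T$, with $P=D\cap T\subset\inte D$. Let $B(P)$ be the framed pure braid group, that is, the fundamental group of the space of embeddings of $P$ in $\inte D$ with a frame at each point. Deleting the points of color $j$ defines a homomorphism $d_j$ on $B(P)$. For $J\subset Y$, call $b\in B(P)$ \emph{$J$-trivial} if $d_jb=1$ for all $j\in J$.

Thicken $D$ to a \emph{box} $D\times I\subset W$ that meets $T$ in $P\times I$. Replacing $P\times I$ by the framed braid $b$ gives a tangle $T*_Db$, well defined up to isotopy. If $b$ is $J$-trivial, we call this operation a \emph{$J$-twist}. Clearly $(T*_Db)-j=(T-j)*_Dd_jb$. Write $T\sim_JT'$ if $T'$ is isotopic to the result of a single $J$-twist on $T$.

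\begin{lemma}\label{thin}
\leavevmode
\begin{enumerate}
\item Let $R\subset N$ be a compact $1$-manifold disjoint from $T$. The result of a $J$-twist on $T$ is isotopic to the result of a $J$-twist whose box misses $R$.
\item $\sim_J$ is an equivalence relation. If $b^{-1}b'$ is $J$-trivial, then $T*_Db\sim_JT*_Db'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a tree in $D$ containing $P$. An isotopy fixed near $P$ shrinks $D$ into any neighborhood of the tree. An ambient isotopy supported away from $T$ moves the tree off $R$, by general position. Transport $b$ along these isotopies.

(2) Twisting by $b$ and then by $b''$ along a parallel disc amounts to twisting by $bb''$. This gives symmetry and the last claim.

For transitivity, let $T_1=T*_{D_1}b_1$ have box $B_1$, and let $(D_2,b_2)$ be a $J$-twist on $T_1$. Since $b_1$ is a braid, the pair $(B_1,B_1\cap T_1)$ is diffeomorphic to a product $(D_1,P_1)\times I$. So an ambient isotopy preserving $T_1$ shrinks $B_1$ into any neighborhood of a tree in a level disc. The same holds for $D_2$. Slide the two trees along $T_1$ until they meet it in distinct points, and then separate them by general position. This gives an ambient isotopy that preserves $T_1$ and moves $D_2$ off $B_1$. Now we have two twists on $T$ with disjoint boxes. Join $D_1$ to $D_2$ by a band that misses $T$ and respects the coorientations, and place $b_1$ and $b_2$ side by side. The resulting braid is $J$-trivial.
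\end{proof}

The next statement is the version of \cite[Theorem 9]{Hab07} and \cite[Proposition 4.1]{MY06} that we need. It allows framings and several arcs of each color.

\begin{lemma}[Main lemma]\label{brunnian}
Suppose that $|Y|\geq2$ and that $T-j$ is trivial for every $j\in Y$. Then $T\sim_YT^0$.
\end{lemma}

\begin{proof}
We prove $T\sim_JT^0$ for all $J\subset Y$, by induction on $|J|$. Each color of $T$ is trivial by itself. So by general position $T$ can be changed into $T^0$ by isotopies and finitely many crossing changes between different colors. A crossing change is a twist along a disc meeting two strands. Hence $T\sim_\varnothing T^0$.

Suppose that $T$ is isotopic to $T^0*_Db$ with $b$ $J$-trivial. Let $j\notin J$ and $J'=J\cup\{j\}$. Put $T'=T^0-j$, $P'=D\cap T'$ and $\beta=d_jb\in B(P')$. Then $\beta$ is $J$-trivial.

\textbf{Step 1: Move the color $j$ out of the way.}
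By hypothesis $T'*_D\beta$ is trivial. Choose an isotopy that trivializes it, and a neighborhood $U$ of $\partial N\cup|K_{y_0}|$ that misses both the box and the support of this isotopy. Choose a path in $\R^2$ from $j$ to a point very near $y_0$ that avoids the other labels. Push the middle parts of the arcs $|K_j|$ along this path, letting their ends trail in a thin collar of $\partial N$. This is an isotopy $C_t$ of $C_0=|K_j|$ in $W-T'$, with $C_1\subset U$. Put $T_t=T'\cup C_t$. By the choice of $U$, the tangle $T_1*_D\beta$ is isotopic to $T_1$, so it is trivial.

By general position we may assume that $C_t\cap D$ is finite for all $t$. We may also assume that $C_t$ is transverse to $D$ and misses $\partial D$, except at finitely many times in $(0,1)$. Call the other times \emph{regular}.

\textbf{Step 2: Follow the twist along the isotopy.}
Call a closed disc $E\subset\inte D$ \emph{admissible at time $t$} if $P'\subset\inte E$ and $E\cap C_t=\varnothing$. Such discs exist at every time. The inclusion $E\subset D$ identifies the two framed braid groups of $P'$, so $T_t*_E\beta$ is defined.

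If $t$ is regular, then $T_t*_E\beta$ is isotopic to $T_t*_Db_E$, where $b_E\in B(D\cap T_t)$ is $\beta$ inside $E$ and is constant on the points of color $j$. The braid $b_E$ is $J$-trivial and $d_jb_E=\beta$. Any two $J$-trivial braids with the same image under $d_j$ differ by a $J'$-trivial braid. So by Lemma \ref{thin} the $\sim_{J'}$-class of $T_t*_E\beta$ does not depend on $E$. For the same reason, at $t=0$ it is the class of $T^0*_Db$, that is, of $T$.

Let $t_0$ be any time and let $E$ be admissible at $t_0$. A thin box on $E$ misses $C_t$ for all $t$ near $t_0$. So the isotopy class of $T_t*_E\beta$ is constant near $t_0$. Therefore the $\sim_{J'}$-class is the same at all regular times. At $t=1$ it is the class of $T^0$, by Step 1.
\end{proof}

\section{The main theorem}

We first treat manifolds with boundary.

\begin{thm}\label{boundary}
For $N$ as in \S\ref{setting}, the group $G=\Diff^r_0(N)$ is boundedly acyclic.
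\end{thm}

If $k=0$, this is Lemma \ref{displace}. So assume $k\geq1$.

\begin{definition}
Let $X$ be the simplicial complex whose vertices are the systems $gK_y$ and whose simplices are the sets $\{gK_y:y\in Y\}$. Here $g\in G$, $y\in\R^{n-1}$, and $Y\subset\R^{n-1}$ is finite and nonempty.
\end{definition}

\begin{lemma}\label{quotient}
$X_\bullet/G$ is boundedly acyclic. For each $p$, the stabilizers of elements of $X_p$ are boundedly acyclic and have finitely many isomorphism types.
\end{lemma}

\begin{proof}
Two tuples lie in the same orbit exactly when they have the same labels. So $X_p/G=(\R^{n-1})^{p+1}$, and Lemma \ref{action}(1) applies. The stabilizer of a tuple with set of labels $Y$ is conjugate to $G\cap\Diff^r_c(W_Y)$. This group contains $\Diff^r_0(W_Y)$, so it is boundedly acyclic by Lemmas \ref{complement} and \ref{displace}. Compactly supported diffeomorphisms of $\R^{n-1}$ act on $N$ through $\kappa$ and normalize $G$. Hence the isomorphism type depends only on $|Y|$.
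\end{proof}

It remains to check the hypotheses of Proposition \ref{cone}.

\begin{lemma}\label{replace}
Let $L$ be a finite complex, $f\colon L\to X$ a simplicial map, and $\Gamma\subset\inte N$ a finite smooth graph. There is a simplicial map $f'\colon L\to X$ such that:
\begin{enumerate}
\item $f(\sigma)\cup f'(\sigma)$ is a simplex for every $\sigma\in L$;
\item the systems $f'(v)$, for the vertices $v$ of $L$, are smooth and have distinct labels, and their cores miss each other and $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_v$ be the label of $f(v)$. For each $\sigma$ choose $g_\sigma\in G$ with $f(v)=g_\sigma K_{y_v}$ for all $v\in\sigma$, and write $g_v=g_{\{v\}}$. Choose disjoint closed balls $B_v\subset\R^{n-1}$, with centers $y_v'$, that miss all the $y_u$. Take $B_v$ so close to $y_v$ that $g_\sigma\kappa=g_v\kappa$ over $B_v$ whenever $v\in\sigma$. Let $U_v$ be the image under $g_v\kappa$ of the tubes over $\inte B_v$.

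For a given $\sigma$, the sets $U_v$ with $v\in\sigma$ miss each other and the cores of $f(\sigma)$. So for any $h_v\in\Diff^r_0(U_v)$, the map $f'(v)=h_vg_vK_{y'_v}$ satisfies
\[
f(\sigma)\cup f'(\sigma)=\Big(\prod_{v\in\sigma}h_v\Big)g_\sigma\{K_{y_v},K_{y'_v}:v\in\sigma\}.
\]
This is a simplex. By (F3) we can choose $h_v$ so that $f'(v)$ is smooth. The cores are already disjoint near $\partial N$. Since $n\geq3$, further small smooth isotopies inside the $U_v$ give (2).
\end{proof}

\begin{lemma}\label{pi1}
$X$ is connected and $\pi_1(X)$ is abelian.
\end{lemma}

\begin{proof}
Let $\Delta\subset X$ be the infinite simplex spanned by all the $K_y$, so that $X=G\Delta$. By (F1), $G$ is generated by $\Diff^r_0(W_y)$ and $\Diff^r_0(W_{y'})$ for any $y\neq y'$. Each of these groups fixes a vertex of $\Delta$. Hence $X$ is connected.

We claim that the stabilizer $A_y$ of $K_y$ acts trivially on $\pi_1(X,K_y)$. Let $\gamma$ be an edge loop at $K_y$, viewed as a map from a subdivided interval, and let $\Gamma\subset W_y$ be a finite graph. By Lemma \ref{replace}, $\gamma$ is homotopic to a based loop all of whose vertices have cores missing $\Gamma$. So there is a neighborhood $U$ of $\Gamma$ such that every element of $A_y$ supported in $U$ fixes $[\gamma]$. Taking for $\Gamma$ the points of $W_y$ and using (F1), we see that $\Diff^r_0(W_y)$ acts trivially on $\pi_1(X,K_y)$. Now take for $\Gamma$ the spine. Any $a\in A_y$ is conjugated into $\Diff^r_c(U)$ by an element of $\Diff^r_0(W_y)$. Hence $a$ fixes $[\gamma]$, which proves the claim.

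The rest is a standard argument; compare \cite{Arm68}. Let $\widehat G$ be the extension of $G$ by the deck group $\pi\cong\pi_1(X)$ that acts on the universal cover $\widetilde X$. Lift $\Delta$ to a simplex $\widetilde\Delta$ with vertices $\widetilde K_y$. Let $\widehat H\leq\widehat G$ be generated by the stabilizers of the $\widetilde K_y$. By the claim, $\widehat H$ centralizes $\pi$. Every edge at $\widetilde K_y$ is the translate of an edge of $\widetilde\Delta$ by the stabilizer of $\widetilde K_y$. Since $\widetilde X$ is connected, every vertex lies in $\widehat H\widetilde\Delta$. Thus $\widehat H$ is transitive on the vertices with label $y$ and contains the stabilizer of one of them. So $\widehat H=\widehat G$, and $\pi$ is central.
\end{proof}

\begin{lemma}\label{high}
If $n\geq4$, any finitely many smooth vertices $Q_y$ with distinct labels $y$ and disjoint cores span a simplex.
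\end{lemma}

\begin{proof}
Here $N$ is simply connected and $n\geq4$. By general position and isotopy extension, we may assume that each $Q_y$ has the same parametrized core as $K_y$. On each arc the two framings differ by an element of $\pi_1SO(n-1)=\Z/2$. If all these elements vanish, an isotopy supported near the cores finishes the proof.

Fix one arc. Collapsing the complement of a thin tube around it, using $K_y$ or $Q_y$, gives two maps $N\to S^{n-1}$. As $Q_y=gK_y$ for some $g\in G$, they are homotopic relative to $\partial N$, even if $r=0$. By the Pontryagin--Thom construction, the two framed arcs and the two vertical segments joining their ends bound a framed surface in $N\times I\subset\R^{n+1}$. If we use the framing of $K_y$ on both arcs, the same closed curve bounds the product of the arc with $I$. Changing the framing by the generator of $\pi_1SO(n-1)$ changes the class of the curve in $\Omega_1^{\mathrm{fr}}=\Z/2$. So the two framings agree.
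\end{proof}

\begin{lemma}\label{apex}
Let $L$ be collapsible, and let $u\mapsto Q_u$ be a simplicial map $L\to X$ whose values are smooth, with distinct labels and disjoint cores. Write $Q_\sigma=\{Q_u:u\in\sigma\}$. Then there is a vertex $K$ such that $Q_\sigma\cup\{K\}$ is a simplex for all $\sigma\in L$.
\end{lemma}

\begin{proof}
For $n\geq4$, choose a smooth vertex $K$ with a new label in general position, and apply Lemma \ref{high}.

Let $n=3$. By (F4), every simplex with smooth vertices has the form $g\{K_y:y\in Y\}$ with $g\in\Diff^\infty_0(N)$. Write $L$ as a sequence of elementary expansions. For each complex $L'$ in this sequence we construct a smooth vertex $K$ such that:
\begin{itemize}
\item $K$ has a new label, and its core misses $|Q_u|$ for all vertices $u$ of $L$;
\item $Q_\sigma\cup\{K\}$ is a simplex for all $\sigma\in L'$.
\end{itemize}
If $L'$ is a vertex $u$, take a parallel copy of $Q_u$ and put it in general position.

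Suppose that $K$ works for $L'$, and that the next expansion adds $\tau$ and $\sigma=\tau\cup\{v\}$. After applying an element of $\Diff_0^\infty(N)$, we may assume that $Q_v=K_{y_0}$. Consider the tangle $T$ in $W=W_{y_0}$ formed by $K$ and $Q_\tau$, and let $Y$ be its set of colors. Delete any one color and add $Q_v$. The result is either $Q_\sigma$, or $Q_{\sigma-\{u\}}\cup\{K\}$ with $u\in\tau$. In both cases it is a simplex. It is therefore the image of a standard simplex under a smooth element of $G$ that fixes the germ $K_{y_0}$. By Lemma \ref{invisible}, $T-j$ is trivial for all $j\in Y$.

By Lemma \ref{brunnian}, some $Y$-twist makes $T$ trivial. By Lemma \ref{thin}(1), we may assume that its box misses $|Q_u|$ for all $u\notin\tau$. Apply this twist to the whole family $\mathcal F$ consisting of $K$ and all the $Q_u$, and call the result $\mathcal F'$. For each $j\in Y$, the families $\mathcal F-j$ and $\mathcal F'-j$ are isotopic, by an isotopy inside the box.

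Taking for $j$ the color of $K$, we can move $\mathcal F'$ by an ambient isotopy so that it consists of the original systems $Q_u$ and one new system $K'$. Since the twist made $T$ trivial, $Q_\sigma\cup\{K'\}$ is a simplex, and so is its face $Q_\tau\cup\{K'\}$. If $\sigma'\in L'$, then $\sigma'$ omits some $u\in\tau$, because $\tau\notin L'$. Taking for $j$ the color of $Q_u$, we see that $Q_{\sigma'}\cup\{K'\}$ is isotopic to $Q_{\sigma'}\cup\{K\}$. So it is a simplex too, and $K'$ works for the expanded complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
By Lemmas \ref{replace}, \ref{pi1} and \ref{apex}, Proposition \ref{cone} applies to $X$. So $X_\bullet$ is connected and boundedly acyclic. Now use Lemma \ref{quotient} and Lemma \ref{action}(2).
\end{proof}

We pass to closed manifolds by means of the fat points of \cite{MN23}, lifted to the universal cover. Let $M$ be a closed connected $n$-manifold, $n\geq2$, and orient its universal cover $\widetilde M$. Let $\widetilde G$ be the group of endpoints of lifts to $\widetilde M$ of $C^r$-isotopies of $M$ starting at the identity. It maps onto $\Diff^r_0(M)$. The kernel consists of deck transformations that commute with all deck transformations, so it is abelian.

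A \emph{fat point} is the germ at $0$ of an orientation-preserving $C^r$-embedding $\R^n\to\widetilde M$. Its \emph{core} is the image of $0$ in $M$. Having distinct cores is a generic relation. Let $Z_\bullet$ be the associated semi-simplicial set.

\begin{lemma}\label{transitive}
$\widetilde G$ acts transitively on $Z_p$ for every $p$.
\end{lemma}

\begin{proof}
By (F3) we can make the germs smooth. Removing the preimages of finitely many points of $M$ leaves $\widetilde M$ connected. So we can move the points to prescribed positions one at a time, by lifts of isotopies of $M$. Two smooth orientation-preserving germs at the same point differ by an isotopy supported near that point.
\end{proof}

\begin{lemma}\label{abelian}
Let $F\subset M$ be finite. Suppose that $h,h'\in\Diff^r_c(M-F)$ are joined to the identity by isotopies of $M$ that fix $F$ pointwise. Then $h$ and $h'$ commute modulo $\Diff^r_0(M-F)$.
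\end{lemma}

\begin{proof}
Let $B$ be a union of small disjoint open balls around the points of $F$. Apply (F2) to the manifold $M-F$ and the compact set $M-B$. It shows that $h$ and $h'$ are congruent modulo $\Diff^r_0(M-F)$ to elements of $\Diff^r_c(B-F)$. Since $B-F\cong\partial B\times\R$, Lemma \ref{displace} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{three}]
Let $M$ be a closed connected $3$-manifold or a sphere $S^n$ with $n\geq4$. Let $H\leq\widetilde G$ be the stabilizer of a simplex of $Z_\bullet$, with set of cores $F$. Since $H$ fixes a point of $\widetilde M$, it embeds in $\Diff^r_c(M-F)$. It contains $\Diff^r_0(M-F)$, which is boundedly acyclic by Theorem \ref{boundary}, because $M-F$ is diffeomorphic to the interior of a manifold $N$ as in \S\ref{setting}.

An element of $H$ comes from an isotopy $h_t$ of $M$ under which each point of $F$ traces a null-homotopic loop. As $n\geq3$, the loop $h_t|_F$ is null-homotopic in the space of embeddings of $F$ in $M$. Evaluation on $F$ is a fibration from $\Diff^\infty_0(M)$ to this space. So there is a loop of diffeomorphisms $k_t$, based at the identity, with $k_t|_F=h_t|_F$. The isotopy $k_t^{-1}h_t$ fixes $F$ and ends at $h_1$. By Lemma \ref{abelian}, $H/\Diff^r_0(M-F)$ is abelian. So $H$ is boundedly acyclic by Lemma \ref{ext}.

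The quotient $Z_\bullet/\widetilde G$ has one simplex in each dimension, so it is boundedly acyclic. By Lemma \ref{action}, $\widetilde G$ is boundedly acyclic, and by Lemma \ref{ext} so is $\Diff^r_0(M)$. Together with Theorem \ref{boundary} and Lemma \ref{ext}, this proves Theorem \ref{three}.

Finally let $M=S^n$, $n\geq3$. By Lemma \ref{transitive}, every element of $\Diff^r_+(S^n)$ is congruent modulo $\Diff^r_0(S^n)$ to an element of $\Diff^r_c(\R^n)$. So $\Diff^r_+(S^n)/\Diff^r_0(S^n)$ is abelian by Lemma \ref{displace}, and Theorem \ref{main} follows from Lemma \ref{ext}.
\end{proof}

\section{The two-dimensional sphere}

In this section we prove Theorem \ref{two}. Let $G=\Diff^r_+(S^2)$, acting on the complex $Z_\bullet$ of fat points. The stabilizer of a simplex with cores $x_0,\dots,x_p$ is
\[
G_{x_0\dots x_p}=\Diff^r_c(S^2-\{x_0,\dots,x_p\}).
\]
The action is transitive in each dimension. As in the proof of \cite[Theorem 3.3]{MN23}, the double complex $\ell^\infty(G^{q+1}\times Z_p)^G$ gives a spectral sequence
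\[
E_1^{p,q}=H^q_b(G_{x_0\dots x_p})\ \Longrightarrow\ H_b^{p+q}(G),
\]
in which $d_1$ is the alternating sum of the restrictions from the stabilizers of the faces. We have $E_2^{p,0}=0$ for $p>0$, and $E_1^{p,1}=0$ for all $p$. By Lemma \ref{displace}, $E_1^{0,q}=E_1^{1,q}=0$ for $q>0$. So in total degrees $1$ to $4$ only $E_2^{2,2}$ remains, and it suffices to prove that
\begin{equation}\label{goal}
d_1\colon E_1^{2,2}\longrightarrow E_1^{3,2}\quad\text{is injective.}
\end{equation}

We recall some standard facts; see \cite{Bou95}. Every class in $H^2_b(\Lambda)$, for any group $\Lambda$, has a unique \emph{homogeneous} representative, that is, a bounded cocycle $c$ with $c(g^l,g^m)=0$ for all $g\in\Lambda$ and $l,m\in\Z$. By uniqueness, $c$ is invariant under conjugation and vanishes on boundedly acyclic subgroups. Let $\widehat\Lambda=\R\times\Lambda$ be the central extension with product $(s,g)(t,h)=(s+t+c(g,h),gh)$. Put $\hat g=(0,g)$ and $\varphi(s,g)=s$. Then $\varphi$ is a homogeneous quasimorphism, hence a class function, and
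\begin{equation}\label{effect}
\varphi(p\hat v)-\varphi(p)=c(g,v)\qquad\text{for every lift $p$ of $g$.}
\end{equation}
The map $g\mapsto\hat g$ is a homomorphism on any subgroup on which $c$ vanishes. Lifts of commuting elements commute: if $[\hat g,\hat h]$ is the central element $t$, then $[\hat g,\hat h^m]$ is the central element $mt$, and $\varphi$ is bounded on commutators.

The next lemma says that a suitable element supported outside a disc hides everything that happens inside the disc.

\begin{lemma}\label{absorb}
Let a smooth circle cut $S^2$ into open discs $V$ and $D$. Let $y,z\in D$ be distinct, and let $x_1,\dots,x_m\in V$, not necessarily distinct. Let $c_i$ be a homogeneous cocycle on $\Lambda_i=G_{x_iyz}$, and let $g\in\bigcap_i\Lambda_i$. For every $\epsilon>0$ there is $u\in\Diff^r_c(D-\{y,z\})$ such that
\[
c_i(gu,v)\leq\epsilon\qquad\text{for all $i$ and all }v\in\Diff^r_c(V-\{x_i\}).
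\]
\end{lemma}

\begin{proof}
Call $v\in\Lambda_i$ \emph{small} if $v\in\Diff^r_c(V'-\{x_i\})$ for some open disc $V'$ that contains $x_i$ but neither $y$ nor $z$. Let $S_i$ be the supremum of $c_i(h,v)$ over all $h\in\Lambda_i$ and all small $v$. By \eqref{effect} and conjugation invariance, inserting $\hat v$ anywhere in a word of $\widehat\Lambda_i$, with $v$ small, raises $\varphi$ by at most $S_i$.

Fix $\eta>0$, and choose $h_i$ and a small $v_i$, with disc $V_i$, such that $c_i(h_i,v_i)>S_i-\eta$. Both elements are the identity on a little disc around $x_i$ inside $V_i$. Some element of $\Lambda_i$ expands this little disc over $\overline V$. After conjugating by it, we have $h_i,v_i\in\Diff^r_c(D-\{y,z\})$ and $V\subset V_i$. For a large integer $l$ put
\[
u=U_{1,j_1}\cdots U_{m,j_m},\qquad U_{i,j}=(h_iv_i)^jh_i^{\,l-j},
\]
where $j_1,\dots,j_m$ are chosen independently and uniformly in $\{1,\dots,l\}$. Let $\delta_i(u)$ be the supremum of $c_i(gu,v)$ over $v\in\Diff^r_c(V-\{x_i\})$. Taking $v=1$ shows that $\delta_i(u)\geq0$.

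Fix $i$ and all the indices other than $j=j_i$, and work in $\widehat\Lambda_i$. Let $p$ and $q$ be lifts of the parts of the word $gu$ before and after $U_{i,j}$. Put
\[
w_j=p\,(\hat h_i\hat v_i)^j\,\hat h_i^{\,l-j}q,\qquad e_j=\varphi(w_j)-\varphi(w_{j-1}).
\]
Since $\varphi$ is a homogeneous class function of defect $\|c_i\|_\infty$,
\begin{equation}\label{average}
\sum_{j=1}^le_j=\varphi(w_l)-\varphi(w_0)\geq l\,c_i(h_i,v_i)-2\|c_i\|_\infty.
\end{equation}
Let $v\in\Diff^r_c(V-\{x_i\})$. Then $\hat v$ commutes with $\hat h_i$ and $q$, since the supports are disjoint. So
\[
w_j\hat v=p\,(\hat h_i\hat v_i)^{j-1}\hat h_i\,(\hat v_i\hat v)\,\hat h_i^{\,l-j}q.
\]
Both $v_i$ and $v$ lie in $\Diff^r_c(V_i-\{x_i\})$, which is boundedly acyclic by Lemma \ref{displace}. Hence $\hat v_i\hat v=\widehat{v_iv}$, and $v_iv$ is small. Thus $w_j\hat v$ is obtained from $w_{j-1}$ by a single insertion, and
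\[
c_i(gu,v)=\varphi(w_j\hat v)-\varphi(w_j)\leq S_i-e_j.
\]
By \eqref{average}, the expectation of $\delta_i(u)$ is at most $\eta+2\|c_i\|_\infty/l$. For $\eta$ small and $l$ large, some choice of the indices therefore gives $\sum_i\delta_i(u)\leq\epsilon$.
\end{proof}

Now let $\alpha\in E_1^{2,2}$ with $d_1\alpha=0$. For each triple of fat points, $\alpha$ determines a homogeneous cocycle $c_{xyz}$ on the stabilizer $G_{xyz}$; we denote fat points by their cores. For each quadruple $(x,w,y,z)$, uniqueness of homogeneous representatives gives an exact identity on $\Lambda=G_{xwyz}$:
\begin{equation}\label{beta}
\beta:=c_{wyz}-c_{xyz}=c_{xwy}-c_{xwz}.
\end{equation}

\begin{lemma}\label{betazero}
$\beta$ vanishes on $\Diff^r_0(S^2-\{x,w,y,z\})$.
\end{lemma}

\begin{proof}
Choose open discs $V_0$ and $V$ with smooth boundaries such that $x,w\in V_0$, $\overline{V_0}\subset V$ and $y,z\notin\overline V$. Put $D=S^2-\overline{V_0}$ and $D_0=S^2-\overline V$, and let
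\begin{align*}
A&=\Diff^r_c(V-\{x,w\}),&A_0&=\Diff^r_c(V_0-\{x,w\}),\\
B&=\Diff^r_c(D-\{y,z\}),&B_0&=\Diff^r_c(D_0-\{y,z\}).
\end{align*}
Then $A_0\leq A$, $B_0\leq B$ and $[A,B_0]=[A_0,B]=1$. By Lemma \ref{displace}, the first expression in \eqref{beta} shows that $\beta$ vanishes on $A$, and the second shows that it vanishes on $B$. Let $(\widehat\Lambda,\varphi)$ be the central extension defined by $\beta$.

Fix $p\in\widehat\Lambda$. Call $u\in B_0$ \emph{$\epsilon$-good at $p$} if
\[
|\varphi(p\hat u\hat a)-\varphi(p\hat u)|\leq\epsilon\qquad\text{for all }a\in A.
\]
Similarly, call $v\in A_0$ $\epsilon$-good at $p$ if $|\varphi(p\hat v\hat b)-\varphi(p\hat v)|\leq\epsilon$ for all $b\in B$. Good elements $u$ exist for every $\epsilon$, by \eqref{effect} and Lemma \ref{absorb} applied to $\pm c_{wyz}$ and $\pm c_{xyz}$. Good elements $v$ exist by the same lemma, applied to the discs $D$ and $V_0$ and the cocycles $\pm c_{xwy}$ and $\pm c_{xwz}$.

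If $u$ is $\epsilon$-good and $v$ is $\epsilon'$-good, then $\hat u\hat v=\hat v\hat u$ gives
\[
|\varphi(p\hat u)-\varphi(p\hat v)|\leq\epsilon+\epsilon'.
\]
So as $\epsilon,\epsilon'\to0$, the numbers $\varphi(p\hat u)$ and $\varphi(p\hat v)$ converge to a common limit $\psi(p)$, independent of all choices. Clearly $|\psi-\varphi|\leq\|\beta\|_\infty$.

Let $a\in A$, and let $u$ be $\epsilon$-good at $p$. Since $\hat a$ commutes with $\hat u$, the element $u$ is $2\epsilon$-good at $p\hat a$, and $|\varphi(p\hat a\hat u)-\varphi(p\hat u)|\leq\epsilon$. Hence $\psi(p\hat a)=\psi(p)$. Using $v$ instead gives $\psi(p\hat b)=\psi(p)$ for $b\in B$. So $\psi$ is constant on the subgroup $\widehat H$ generated by all the $\hat a$ and $\hat b$. Therefore $\varphi$ is bounded on $\widehat H$, and being homogeneous it vanishes there. This means that $\beta$ vanishes on $\langle A,B\rangle$. By (F1), this group contains $\Diff^r_0(S^2-\{x,w,y,z\})$.
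\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Fix a triple $(x,y,z)$, and let $f,f'\in\Diff^r_0(S^2-\{x,y,z\})$. Choose a small closed disc $E$ around $y$ that misses $x$, $z$ and the supports of isotopies from the identity to $f$ and $f'$. Choose a fat point with core $w\in E-\{y\}$. By Lemma \ref{betazero}, $c_{xyz}(f,f')=c_{wyz}(f,f')$. But $f$ and $f'$ lie in the subgroup $\Diff^r_c(S^2-E-\{z\})$ of $G_{wyz}$, which is boundedly acyclic by Lemma \ref{displace}. So $c_{xyz}(f,f')=0$.

Thus $\alpha$ restricts to zero on $\Diff^r_0(S^2-\{x,y,z\})$. The pure mapping class group of the sphere with three marked points is trivial. So by Lemma \ref{abelian} the quotient of $G_{xyz}$ by this subgroup is abelian, and Lemma \ref{ext} gives $\alpha=0$. This proves \eqref{goal}, and with it the theorem.
\end{proof}

\end{document}
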